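\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\tG}{\widetilde G}
\newcommand{\tM}{\widetilde M}
\newcommand{\tI}{\widetilde I}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title{Rationality of cuspidal reducibility points for covers of $p$-adic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\tG$ be a finite central extension of a connected reductive group over a $p$-adic field, and let $\sigma$ be a unitary cuspidal representation of a maximal Levi subgroup of $\tG$. We prove that the reducibility points of the representations induced from the twists of $\sigma$ are rational. More precisely, the two Hecke algebra parameters which determine the Plancherel measure of $\sigma$ are powers of $p$, and they are bounded independently of $\sigma$ and of the cover. If the cardinality $q$ of the residue field is prime, or is large in terms of the root system, they are powers of $q$. We deduce that square integrable representations of $\tG$ have rational exponents, and that the reducibility points of the $n$-fold cover of a Chevalley group are $O(1/n)$. The cover may be wild, the group need not be tame or quasi-split, and $\sigma$ need not be generic.
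\end{abstract}

\section{Introduction}
Let $G$ be a connected reductive group over a finite extension $F$ of $\Q_p$ whose residue field has $q$ elements. Let $P=MN$ be a maximal parabolic subgroup with modulus character $\delta_P$, and let $\sigma$ be an irreducible unitary cuspidal representation of $M$. The composition of the two standard intertwining operators attached to $\sigma\otimes\delta_P^s$ is a scalar $j$, the reciprocal of the Plancherel measure. By a theorem of Silberger \cite{Sil}, after an imaginary shift of $s$ one has
\begin{equation}\label{shape}
j=c\,\frac{(1-az)(1-a^{-1}z)(1+bz)(1+b^{-1}z)}{(1-z^2)^2},
\end{equation}
where $z$ is a positive power of $q^{-s}$, $c>0$ and $a\ge b\ge 1$. Off the imaginary axis, the induced representation reduces exactly at the zeros of $j$. The numbers
$$q_1=ab,\qquad q_0=a/b$$
are the parameters of the affine Hecke algebra attached to $\sigma$.

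Harmonic analysis gives $q_0$ and $q_1$ only as real numbers. Lusztig conjectured that they are integral powers of $q$, see \cite{Lus} and part (i) of the conjecture in the introduction of \cite{Sol}. In particular the reducibility points should be rational. Shahidi \cite{Sh} proved rationality for generic representations of quasi-split groups. Lusztig's conjecture was verified for most simple groups by Solleveld \cite{Sol}, and for tame groups and large $p$ by Ohara \cite{Oh}. The recent preprints \cite{Ty} and \cite{HT} construct types for linear groups and study their Hecke algebras also for small $p$.

The same questions arise for a finite central extension $\tG$ of $G$, and here much less is known. Whittaker models are not unique, so Shahidi's method does not apply, and there is no endoscopic classification in general. The Plancherel measures of the principal series of covers of $SL_2(F)$ were computed in \cite{GS} and, allowing $p$ to divide the degree, in \cite{Sz}. Zou \cite{Zou} found cuspidal reducibility points for tame covers of $GL_r(F)$. Heiermann and Wu \cite{HW} described the Hecke algebras of covers of classical groups and made them explicit for the metaplectic double cover. To our knowledge, even the rationality of the reducibility points has been open for general covers. We prove it for all of them.

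Let $G_{sc}$ be the simply connected cover of the derived group of $G$. Denote by $D$ the least common multiple of the prime-to-$p$ parts of the orders of the reductive quotients of the parahoric subgroups of $G_{sc}$. Put $e=60e_0$, where $e_0$ is the exponent of the center of $G_{sc}$ over $\overline F$. Neither $D$ nor $e$ depends on the cover. Theorem \ref{mainthm} in Section \ref{mainsec} asserts that for every $\tG$ and every $\sigma$,
$$c,\ q_0,\ q_1\in p^{\Z},\qquad q_0+1\mid 2D,\qquad q_1+1\mid 2D,$$
where the Haar measures are normalized as in Section \ref{coversec}. Moreover,
$$q_0,\ q_1\in q^{\Z}\qquad\text{if } q=p \text{ or } q>e^4 .$$

The proof is local and has three steps. We first show that $c$ is a power of $p$. For this we find a representation of the cover of a pro-$p$ Iwahori subgroup on whose isotypic space the intertwining operator has an invertible limit as $z\to0$. A trace computation then expresses $c$ as a ratio of dimensions. Next we show that the numbers $(q_i-1)/(q_i+1)$ are rational, by comparing two formulas for the formal degrees of the square integrable constituents. Finally, the numerator of \eqref{shape} is $\ell$-integral for each prime $\ell\ne p$. Its extreme coefficients equal $c$, so its roots are $\ell$-adic units.

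The main new ingredient is the first step, which rests on a statement about finite groups, Proposition \ref{extremal}. Its starting point is the induction across a single Iwahori decomposition, due to Dat \cite{Dat} and to Crisp, Meir and Onn \cite{CMO}. Lifts across Iwahori decompositions also appear in \cite{Ty} and \cite{HT}, which we do not use. For linear groups, the $\ell$-adic information that we obtain is available from the work of Dat, Helm, Kurinczuk and Moss \cite{DHKM}, which relies on the Fargues--Scholze correspondence. We claim no priority in the linear case. The second step adapts to covers two known ideas: formal degrees are values of Euler--Poincar\'e functions \cite{SS}, and they are residues of the Plancherel measure \cite{Hei}. The passage from powers of $p$ to powers of $q$ is a fixed point count of the kind used in Smith theory \cite{TV}.

Section \ref{presec} collects the facts we need about covering groups. Section \ref{finitesec} deals only with finite groups. The main theorem is proven in Section \ref{mainresec}. In Section \ref{dssec} we apply it to square integrable representations with arbitrary cuspidal support, and in Section \ref{largesec} we let the degree of the cover grow.

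\section{Preliminaries}\label{presec}
\subsection{The covering group}\label{coversec}
We identify algebraic groups over $F$ with their groups of $F$-points. Let
$$1\to\mu_n\to\tG\to G\to1$$
be a topological central extension by a cyclic group of order $n$. An irreducible representation of an arbitrary finite central extension factors through a cyclic one, so nothing is lost. We write $\widetilde X$ for the inverse image of $X\subset G$. The unipotent radicals of the parabolic subgroups lift canonically to $\tG$, and we identify them with their lifts.

All representations are smooth and complex. The standard theory of parabolic induction holds for $\tG$. This includes Jacquet's lemma, the geometric lemma, Casselman's criterion, the Langlands quotient theorem, the Bernstein center and the Plancherel formula. See Section 2 of \cite{Li}, which follows \cite{Wal}, and also \cite{BJ} and \cite{FP}.

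Fix a maximal parabolic subgroup $P=MN$, with opposite $\bar P=M\bar N$. On $G$, $M$, $N$ and $\bar N$ we use Haar measures for which the compact open pro-$p$ subgroups have volumes in $p^{\Z}$. Since $G$ has such subgroups with an Iwahori factorization, we may require that $dg=\delta_P(m)^{-1}du\,dm\,d\bar u$ on $NM\bar N$. The measures on $\tG$ and $\tM$ are fixed by $\vol(\widetilde X)=\vol(X)$.

\begin{lem}\label{small}
There is a compact open subgroup $K_1\subset G$, and a conjugation equivariant section of $\tG\to G$ over the union of the conjugates of $K_1$, which is a continuous homomorphism on each conjugate and agrees with the canonical lifts on unipotent radicals.
\end{lem}
\begin{proof}
Choose a compact open subgroup $K_0$ over which $\tG$ splits, so small that $g=\exp(\frac1n\log g^n)$ for $g\in K_0$ in a faithful representation of $G$. This identity also holds on the conjugates of $K_0$. Hence $g^n\mapsto\tilde g^n$, for $g$ in these conjugates and $\tilde g$ any lift, is well defined and equivariant. On $\{g^n\mid g\in K_0\}$ it equals the given splitting, and we take for $K_1$ an open subgroup contained in this set. If $g^n$ lies in a unipotent radical then so does $g$, which gives the last assertion.
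\end{proof}
We call a subgroup of a conjugate of $K_1$ \emph{small}, and we identify it with its lift.

\subsection{Intertwining operators}\label{intersec}
Let $(\sigma,E)$ be an irreducible unitary cuspidal representation of $\tM$. Write $I_P$ and $I_{\bar P}$ for normalized induction, and $r_P$ for the normalized Jacquet functor. The operators between $I_P(\sigma\otimes\delta_P^s)$ and $I_{\bar P}(\sigma\otimes\delta_P^s)$ given by
$$Jf(g)=\int_{\bar N}f(\bar ug)\,d\bar u,\qquad \bar Jf(g)=\int_Nf(ug)\,du$$
converge absolutely for $\operatorname{Re}(s)\gg0$ and $\operatorname{Re}(s)\ll0$ respectively, and they are rational in $q^{-s}$. Both $\bar JJ$ and $J\bar J$ are equal to a scalar $j$, which is a non-zero rational function.

Pull the cover back to $G_{sc}$, and let $M'$ be the inverse image of $M$ in $G_{sc}$. The image of $\widetilde{M'}$ and the center of $\tM$ generate a normal subgroup of finite index in $\tM$. So the pull-back of $\sigma$ is a finite sum of irreducible unitary cuspidal representations. The flag variety and the groups $N$, $\bar N$ are the same for $G$ and $G_{sc}$. Hence every summand has the same function $j$ as $\sigma$. \emph{From here to the end of Section \ref{ladicsec} we therefore assume that $G=G_{sc}$.}

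Let $M^1$ be the subgroup generated by the compact subgroups of $M$. Let $\deg:M\to\Z$ be the surjection with kernel $M^1$ which is positive on the elements contracting $N$. We write the unramified twists of $\sigma$ as $\sigma\otimes y^{\deg}$ with $y\in\C^*$. Thus $J$ converges for small $|y|$. Let $t$ be the number of $y$ with $\sigma\otimes y^{\deg}\simeq\sigma$, and put $z=y^t$. The class of $\sigma\otimes y^{\deg}$ depends only on $z$, and we denote it by $\sigma_z$. For the twist by $\delta_P^s$, $z$ is a positive integral power of $q^{-s}$.

We call $\sigma$ \emph{symmetric} if $\sigma^w\simeq\sigma$ for some $w\in N_G(M)\setminus M$. Such a $w$ inverts the split center of $M$, so a symmetric twist of $\sigma$ is unitary. If $\sigma$ has a symmetric twist, we always replace $\sigma$ by it. The following facts are standard, see Sections IV.1--IV.3 of \cite{Wal}, Section 2.4 of \cite{Li}, and \cite{BJ}.
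\begin{enumerate}
\item[(J1)] $j$ is a rational function of $z$, and $j\ge0$ on the unit circle.
\item[(J2)] If no twist of $\sigma$ is symmetric, then $J$ and $\bar J$ are regular on $\C^*$. If $\sigma$ is symmetric, then $(1-z^2)J$ and $(1-z^2)\bar J$ are regular on $\C^*$, $j(z)=j(z^{-1})$, and the composition factors of $r_PI_P(\sigma_z)$ are $\sigma_z$ and $\sigma_{1/z}$.
\item[(J3)] For $|z|\neq1$, $I_P(\sigma_z)$ is reducible if and only if $j(z)=0$.
\end{enumerate}

Suppose that $\sigma$ is symmetric. Take an element of the split center of $M$ which strictly contracts $N$, and let $m_1$ be a lift of its $n$-th power. Then $m_1$ is central in $\tM$ and $m_1\cdot wm_1w^{-1}\in\mu_n$, so $\sigma(m_1)^{2n}=1$. We put $m_0=m_1^{2nt}$. Thus
\begin{equation}\label{mzero}
\sigma_z(m_0)=z^{l}\qquad\text{for a positive even integer } l.
\end{equation}

\subsection{The Plancherel formula}\label{plansec}
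Since $M/M^1$ is cyclic, the restriction of $\sigma$ to $\tM^1$ is multiplicity free. Let $\tau$ be one of its irreducible summands. The matrix coefficients of $\tau$ have compact support, and the irreducible representations of $\tM$ containing $\tau$ are the $\sigma_z$. Let $d$ be the formal degree of $\tau$. If $\phi$ is a matrix coefficient of $\tau$ with $\phi(1)=1$, then
\begin{equation}\label{schur}
d^{-1}=\int_{M^1}\phi(m)\phi(m^{-1})\,dm.
\end{equation}
Applying the Plancherel formula of $\tM$ to $m\mapsto\phi(m^{-1})$ shows that $d$ is also the Plancherel mass of the circle $\{\sigma_z\mid|z|=1\}$.

Assume that $\sigma$ is symmetric. For $f\in C_c^\infty(\tG)$, let $f_\sigma\in C_c^\infty(\tG)$ be its projection to the Bernstein component of $(\tM,\sigma)$. With our measures, the Plancherel formula of $\tG$ (Theorem VIII.1.1 of \cite{Wal}, Section 2 of \cite{Li}) gives
\begin{equation}\label{planch}
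f_\sigma(1)=\frac d2\int_{|z|=1}\frac{\tr I_P(\sigma_z)(f)}{j(z)}\,\frac{dz}{2\pi iz}+\sum_\pi d(\pi)\tr\pi(f).
\end{equation}
The sum runs over the irreducible square integrable representations in the component, and $d(\pi)$ is the formal degree.

\subsection{Euler--Poincar\'e functions}
The next lemma is the construction of Schneider and Stuhler \cite{SS}, carried over to covers.

\begin{lem}\label{ep}
Let $\Gamma$ be $G$ or $M^1$, and let $\pi$ be an irreducible admissible representation of $\widetilde\Gamma$. There is $f^\pi\in C_c^\infty(\widetilde\Gamma)$ such that for every admissible $\pi'$,
$$\tr\pi'(f^\pi)=\sum_i(-1)^i\dim\Ext^i_{\widetilde\Gamma}(\pi,\pi'),$$
and the $\Ext$ groups vanish for large $i$. We have $f^\pi(1)\in\Q$. If $\Gamma=G$, then $Df^\pi(1)\in\Z[1/p]$.
\end{lem}
\begin{proof}
The group $\Gamma$ acts on the reduced building with compact open stabilizers $\Gamma_C$ and finitely many orbits of facets $C$. Let $U_C$ be the groups attached to the facets in Chapter I of \cite{SS}. Take their level so large that all of them are small and $\pi^{U_x}\neq0$ for some vertex $x$.

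These groups are permuted by conjugation, and $U_C$ is the product, in any order, of the $U_x$ over the vertices $x$ of $C$. Also $U_{x'}\subset U_xU_{x''}$ whenever the vertex $x'$ is adjacent to $x$ and lies in the hull of $x$ and $x''$, see Section 2 of \cite{MS}. The first two properties hold for the lifts by Lemma \ref{small}. So does the third, because in a relation $u'=uu''$ all three elements lie in the small group $U_xU_{x'}$.

Hence the projections of $\pi$ onto the spaces $\pi^{U_x}$ form a consistent system of idempotents in the sense of \cite{MS}. Theorem 2.4 of \cite{MS} states that the cellular chain complex of such a system resolves the sum of the images of the idempotents, which here is $\pi$. The terms of this finite complex are finite sums of the projective representations compactly induced from $\pi^{U_C}\otimes\varepsilon_C$, where $\varepsilon_C$ is the orientation character of $\Gamma_C$. Let $\chi_C$ be the character of $\pi^{U_C}\otimes\varepsilon_C$, extended by zero outside $\widetilde\Gamma_C$. By Frobenius reciprocity,
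$$f^\pi=\sum_{C \bmod \Gamma}(-1)^{\dim C}\vol(\Gamma_C)^{-1}\,\overline{\chi_C}$$
has the required traces. Its value at $1$ is rational. If $\Gamma=G$, then $\Gamma_C$ is a parahoric subgroup, so $D/\vol(\Gamma_C)\in\Z[1/p]$.
\end{proof}

\section{Finite groups with Iwahori decompositions}\label{finitesec}
\subsection{One decomposition}
An \emph{Iwahori decomposition} of a finite group $H$ is a triple of subgroups $(U,L,\bar U)$ such that $L$ normalizes $U$ and $\bar U$ and the product map $U\times L\times\bar U\to H$ is bijective. For a representation $\rho$ of $L$, let
$$R:\Ind_{LU}^H\rho\to\Ind_{L\bar U}^H\rho,\qquad \bar R:\Ind_{L\bar U}^H\rho\to\Ind_{LU}^H\rho$$
be the operators of averaging on the left over $\bar U$ and over $U$. We call a representation of $H$ \emph{balanced} if it has a non-zero $U$-fixed vector and a non-zero $\bar U$-fixed vector. The following lemma is contained in Section 2 of \cite{CMO}. We include the short proof.

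\begin{lem}\label{lift}
For $\rho\in\Irr L$, the representations $\Ind_{LU}^H\rho$ and $\Ind_{L\bar U}^H\rho$ have a unique common constituent $i(\rho)$, and it has multiplicity one in both.
\begin{enumerate}
\item The $i(\rho)$ are exactly the balanced irreducible representations of $H$, and $i(\rho)^U\simeq i(\rho)^{\bar U}\simeq\rho$.
\item $\bar RR$ acts on $i(\rho)$ by the scalar $\dim\rho/\dim i(\rho)$.
\end{enumerate}
\end{lem}
\begin{proof}
We have $H=LU\cdot L\bar U$ and $LU\cap L\bar U=L$. By Mackey's formula, for $\rho,\rho'\in\Irr L$,
$$\sum_{\xi\in\Irr H}[\xi^U:\rho]\,[\xi^{\bar U}:\rho']=\dim\Hom_L(\rho,\rho').$$
This proves everything except (2). The operator $\bar RR$ vanishes on the constituents other than $i(\rho)$, so it is enough to show that its trace is $\dim\rho$. Realize $\Ind_{LU}^H\rho$ on the functions on $\bar U$. In
$$\bar RRf(g)=\frac1{|U||\bar U|}\sum_{u,\bar u}f(\bar uug),$$
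only $\bar u=1$ contributes to the diagonal block at $g\in\bar U$. So each of the $|\bar U|$ diagonal blocks is $|\bar U|^{-1}$ times the identity of $\rho$.
\end{proof}

Let $H'$ be a normal subgroup of $H$ such that the intersections $(U',L',\bar U')$ of $(U,L,\bar U)$ with $H'$ form an Iwahori decomposition of $H'$. Write $i'$ for the corresponding map. We call an $H$-orbit in $\Irr H'$ balanced if the sum of its members is balanced.

\begin{lem}\label{normal}
Let $\omega$ be a balanced $H$-orbit in $\Irr H'$, and let $\rho\in\Irr L$.
\begin{enumerate}
\item If $\rho'\in\Irr L'$ occurs in $\theta^{U'}$ for some $\theta\in\omega$, then $i'(\rho')\in\omega$. Any two such $\rho'$ are conjugate under $L$.
\item $i(\rho)$ lies over $i'(\rho')$ for every constituent $\rho'$ of $\rho|_{L'}$.
\item If some constituent of $\Ind_{LU}^H\rho$ lies over $\omega$, then $i(\rho)$ lies over $\omega$.
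\end{enumerate}
\end{lem}
\begin{proof}
Since $[U,L']\subset U\cap H'=U'$, conjugating a representation of $H'$ by an element of $U$ does not change the $L'$-module of its $U'$-fixed vectors. The same holds for $\bar U$ and $\bar U'$.

Fix $\bar\theta\in\omega$ and a constituent $\bar\rho$ of $\bar\theta^{\bar U'}\neq0$. Given $\theta$ and $\rho'$ as in (1), write $\theta={}^{ul\bar u}\bar\theta$ with $u\in U$, $l\in L$, $\bar u\in\bar U$. Put $\theta_1={}^{u^{-1}}\theta={}^{l\bar u}\bar\theta\in\omega$. Then $\theta_1^{U'}$ contains $\rho'$ and $\theta_1^{\bar U'}$ contains ${}^l\bar\rho$. By Lemma \ref{lift}, $\theta_1=i'(\rho')$ and $\rho'\simeq{}^l\bar\rho$. This proves (1).

Now let $\xi$ be a constituent of $\Ind_{LU}^H\rho$ lying over a balanced orbit. Every constituent $\rho'$ of $\rho|_{L'}$ occurs in $\xi^{U'}$, so $i'(\rho')$ belongs to this orbit by (1). Taking $\xi=i(\rho)$ gives (2), and then (3) follows.
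\end{proof}

\subsection{A family of decompositions}\label{familysec}
Let $V$ be a finite dimensional real vector space, and let $\Phi$ be a finite set of non-zero linear forms on $V$. Suppose that $H$ is equipped with subgroups $H_\alpha$, for $\alpha\in\Phi\cup\{0\}$, and with a chain of normal subgroups
$$H=H^0\supset H^1\supset\dots\supset H^m=1.$$
Put $H_\alpha^k=H_\alpha\cap H^k$. We assume the following.
\begin{enumerate}
\item[(A1)] For each $k$, the product map $\prod_\alpha H^k_\alpha\to H^k$ is bijective for any order of the factors.
\item[(A2)] For each $\lambda\in V$, the products $U_\lambda=\prod_{\alpha(\lambda)>0}H_\alpha$ and $L_\lambda=\prod_{\alpha(\lambda)=0}H_\alpha$ are subgroups, and $L_\lambda$ normalizes $U_\lambda$.
\item[(A3)] For each $k<m$ there is $\alpha_k\in\Phi\cup\{0\}$ such that $H^k_\alpha=H_\alpha^{k+1}$ for all $\alpha\ne\alpha_k$.
\end{enumerate}
Every $\lambda\in V$ gives an Iwahori decomposition $(U_\lambda,L_\lambda,U_{-\lambda})$ of $H$ and, by intersection, a decomposition $(U_\lambda^k,L^k_\lambda,U^k_{-\lambda})$ of $H^k$. We use the notation $i_\lambda$, $i^k_\lambda$ and the term $\lambda$-balanced accordingly. A point of a subspace $S\subset V$ is called \emph{generic} if every $\alpha\in\Phi$ vanishing at it vanishes on $S$.

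\begin{lem}\label{wall}
If $\theta\in\Irr H^k$ is $\nu$-balanced for one generic point $\nu$ of $S$, then it is $\lambda$-balanced for all $\lambda\in S$.
\end{lem}
\begin{proof}
We omit the index $k$. The forms in $\Phi$ which do not vanish on $S$ divide $S$ into chambers. If $\lambda$ is in the closure of the chamber of $\nu$, then $U_{\pm\lambda}\subset U_{\pm\nu}$, so $\theta$ is $\lambda$-balanced. It remains to pass from $\nu$ to a point $\nu'$ of an adjacent chamber.

Let $\lambda$ be an interior point of the common face, and put $X_\pm=U_{\pm\nu}\cap L_\lambda$. Then
$$U_{\pm\nu}=U_{\pm\lambda}X_\pm,\qquad U_{\pm\nu'}=U_{\pm\lambda}X_\mp.$$
Thus $\theta^{U_\lambda}$ has non-zero $X_+$-fixed vectors, and $\theta^{U_{-\lambda}}$ has non-zero $X_-$-fixed vectors. By Lemma \ref{lift} these two $L_\lambda$-modules are isomorphic. So each has fixed vectors of both kinds, and $\theta$ is $\nu'$-balanced.
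\end{proof}

For $\xi\in\Irr H$, let $\omega_k(\xi)$ be the $H$-orbit in $\Irr H^k$ lying under $\xi$. Set
$$S_k(\xi)=\{\lambda\in V\mid\omega_k(\xi)\text{ is $\lambda$-balanced}\}.$$

\begin{lem}\label{subspace}
Each $S_k(\xi)$ is a linear subspace of $V$. For $k<m$ it equals either $S_{k+1}(\xi)$ or $S_{k+1}(\xi)\cap\ker\alpha_k$.
\end{lem}
\begin{proof}
We omit $\xi$ and use descending induction, starting from $S_m=V$. Suppose that $S=S_{k+1}$ is a subspace. Clearly $S_k\subset S$. If $\alpha_k(\lambda)=0$ then $U^k_{\pm\lambda}=U^{k+1}_{\pm\lambda}$, so $S\cap\ker\alpha_k\subset S_k$. Assume that $S_k$ contains some $\lambda$ with $\alpha_k(\lambda)\ne0$. We must show that $S_k=S$.

Let $\nu$ be a generic point of $S$. Then $\alpha_k(\nu)\neq0$, so by (A3),
$$L_\nu^k=L_\nu^{k+1},\qquad L_\lambda^k=L_\lambda^{k+1}.$$
By Lemma \ref{normal}(1), $\omega_{k+1}$ contains some $i_\nu^{k+1}(\rho)$. Put $\theta=i_\nu^k(\rho)$. By Lemma \ref{normal}(2) for $H^{k+1}\subset H^k$, the constituents of $\theta|_{H^{k+1}}$ belong to $\omega_{k+1}$. By Lemma \ref{wall}, $\theta$ is balanced for every point of $S$. So it suffices to prove that $\theta\in\omega_k$.

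Write $\theta=i^k_\lambda(\rho_1)$. Since $\lambda\in S_k$, the orbit $\omega_k$ contains some $i_\lambda^k(\rho_2)$. By Lemma \ref{normal}(2), both $i_\lambda^{k+1}(\rho_1)$ and $i_\lambda^{k+1}(\rho_2)$ belong to $\omega_{k+1}$. By Lemma \ref{normal}(1), $\rho_1$ and $\rho_2$ are conjugate under $L_\lambda$. Hence $\theta$ is conjugate to $i_\lambda^k(\rho_2)$.
\end{proof}

\begin{prop}\label{extremal}
Let $\mathcal F$ be a non-empty set of pairs $(\lambda,\rho)$ with $\lambda\in V$ and $\rho\in\Irr L_\lambda$. Among the representations $i_\lambda(\rho)$, $(\lambda,\rho)\in\mathcal F$, there is one, $\xi$, with the following property: if $(\lambda,\rho)\in\mathcal F$ and $\xi$ occurs in $\Ind_{L_\lambda U_\lambda}^H\rho$, then $\xi=i_\lambda(\rho)$.
\end{prop}
\begin{proof}
Choose $\xi$ among these representations so that the sequence
$$\bigl(\dim S_m(\xi),\ \dim S_{m-1}(\xi),\ \dots,\ \dim S_0(\xi)\bigr)$$
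is lexicographically maximal. Suppose that $\xi$ occurs in $\Ind_{L_\lambda U_\lambda}^H\rho$ with $(\lambda,\rho)\in\mathcal F$, and put $\xi'=i_\lambda(\rho)$. If $\lambda\in S_0(\xi)$, then $\xi=\xi'$ by Lemma \ref{lift}.

Otherwise there is $k$ with $\lambda\in S_{k+1}(\xi)$ and $\lambda\notin S_k(\xi)$. By Lemma \ref{subspace}, $\alpha_k(\lambda)\ne0$. By Lemma \ref{normal}(3), $\omega_{k+1}(\xi')=\omega_{k+1}(\xi)$, so $S_i(\xi')=S_i(\xi)$ for all $i>k$. Since $\lambda\in S_k(\xi')$, Lemma \ref{subspace} gives $S_k(\xi')=S_{k+1}(\xi)$, which strictly contains $S_k(\xi)$. This contradicts the choice of $\xi$.
\end{proof}

\section{Main result}\label{mainresec}
\subsection{The constant term}
Let $T$ be a maximal split torus of $M$, let $Z$ be its centralizer, and let $\mathcal A$ be its apartment in the building of $G$. This is a Euclidean affine space under $V=X_*(T)\otimes\R$. Let $\Phi$ be the set of non-divisible roots of $T$ in $G$, and let $N_\alpha$ be the root group of $\alpha\in\Phi$. Let $\nu\in V$ be the unit vector on which the roots of $M$ vanish and the roots of $N$ are positive. We orient $\mathcal A$ so that $P$ is the stabilizer of the point at infinity in the direction $\nu$.

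For $x\in\mathcal A$ and $r>0$, the Moy--Prasad groups $G_{x,r}$ are open normal pro-$p$ subgroups of the stabilizer $G_x$, and they form a basis of neighborhoods of $1$. Each is the product, in any order and with uniqueness, of its intersections with $Z$ and with the $N_\alpha$. See \cite{MP} and Chapter 13 of \cite{KP}. The jumps of the filtration of $N_\alpha$ are values at $x$ of affine roots with gradient $\alpha$ or $2\alpha$, and those of $Z$ do not depend on $x$. We fix $x$ outside a countable union of hyperplanes, so that it lies in an open alcove and no two of these filtrations have a common jump.

Put $I=G_{x,0+}$. Then $G_x=Z^1I$, where $Z^1$ is the maximal compact subgroup of $Z$. Let $\Omega\subset N_G(T)$ be a set of representatives for $W_M\backslash W$, where $W$ and $W_M$ are the Weyl groups of $G$ and $M$. We fix lifts of its elements to $\tG$. We have
\begin{equation}\label{cells}
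G=\bigsqcup_{w\in\Omega}PwI=\bigsqcup_{w\in\Omega}\bar PwI.
\end{equation}
Put $N_w=N\cap wIw^{-1}$ and $\bar N_w=\bar N\cap wIw^{-1}$. The Iwahori factorization of $wIw^{-1}$ gives
\begin{equation}\label{inter}
\bar N\cap PwIw^{-1}=\bar N_w,\qquad N\cap\bar PwIw^{-1}=N_w.
\end{equation}

\begin{lem}\label{buse}
There is a function $\beta:G/I\to\R$ such that $\beta(umg)=\deg(m)+\beta(g)$ for $u\in N$ and $m\in M$, and such that for $w\in\Omega$ and $\bar u\in\bar N$,
$$\beta(\bar uw)\ge\beta(w),\quad\text{with equality if and only if }\bar u\in\bar N_w.$$
\end{lem}
\begin{proof}
On the building consider the Busemann function
$$h(x')=\lim_{r\to\infty}\bigl(\dist(x',x+r\nu)-r\bigr).$$
On $\mathcal A$ it is given by $h(x+v)=-\langle v,\nu\rangle$. The group $P$ shifts $h$ by a homomorphism $P\to\R$ which is trivial on compact subgroups. A central element of $M$ which contracts $N$ translates $\mathcal A$ in the direction $-\nu$. So this homomorphism is $\epsilon\deg$ with $\epsilon>0$. Put $\beta(g)=\epsilon^{-1}h(gx)$.

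Let $N_0$ be the unipotent radical of a minimal parabolic subgroup with $T\subset ZN_0\subset P$. Each $N_0$-orbit in the building meets $\mathcal A$ once, and the resulting retraction onto $\mathcal A$ does not increase distances \cite{BT}. It preserves $h$. Let $x_1$ be the retraction of $\bar uwx$. For large $r$, $\bar u$ fixes $x_2=wx-r\nu$. Thus $\dist(x_1,x_2)\le\dist(\bar uwx,x_2)=r$, and
$$h(\bar uwx)=h(x_1)\ge h(x_2)-r=h(wx).$$
Equality forces $x_1=x_2+r\nu=wx$. Then $\bar u\in N_0G_{wx}\subset PwIw^{-1}$, and $\bar u\in\bar N_w$ by \eqref{inter}. The converse is clear.
\end{proof}

\begin{prop}\label{constant}
The function $j$ is regular at $z=0$, and $c=j(0)$ is an integral power of $p$.
\end{prop}
\begin{proof}
Choose $r_0$ so large that $K=G_{x,r_0}$ is small and $I_P(\sigma)^K\neq0$. By Lemma \ref{small}, $K$ is normal in $\tI$. Put $H=\tI/K$. Let $H_\alpha$ and $H_0$ be the images of $N_\alpha\cap I$ and $\widetilde Z\cap\tI$. The images of the groups $\widetilde{G_{x,r}}$ for $0<r\le r_0$, followed by the trivial group, form a chain of normal subgroups. Conditions (A1) and (A2) follow from the product decompositions above, and (A3) from the choice of $x$.

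For $w\in\Omega$, let $(U_w,L_w,\bar U_w)$ be the Iwahori decomposition of $H$ attached to $w^{-1}\nu$. Let $E_w$ be the space of vectors of $\sigma$ fixed by $M\cap wKw^{-1}$. It is a finite dimensional representation of $L_w$, through conjugation by $w$. Take $y$ real and positive. By \eqref{cells}, the map
$$f\mapsto\bigl(k\mapsto y^{-\beta(w)}f(wk)\bigr)_{w\in\Omega}$$
identifies the $K$-fixed vectors in $I_P(\sigma\otimes y^{\deg})$ and in $I_{\bar P}(\sigma\otimes y^{\deg})$ with
$$X=\bigoplus_w\Ind_{L_wU_w}^HE_w\qquad\text{and}\qquad\bar X=\bigoplus_w\Ind_{L_w\bar U_w}^HE_w.$$
The intertwining operators become $H$-maps $J(y):X\to\bar X$ and $\bar J(y):\bar X\to X$. We view them as block matrices indexed by $\Omega$. Let $R_w$ and $\bar R_w$ be the averaging operators between the $w$-th summands.

A fixed element of $X$ corresponds to a family $f_y(g)=y^{\beta(g)}f(g)$ with $f\in I_P(\sigma)^K$. For small $y$ and $k\in\tI$,
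$$y^{-\beta(w)}Jf_y(wk)=\int_{\bar N}y^{\beta(\bar uw)-\beta(w)}f(\bar uwk)\,d\bar u.$$
By Lemma \ref{buse} and dominated convergence, this tends to $\int_{\bar N_w}f(\bar uwk)\,d\bar u$ as $y\to0$. Hence
\begin{equation}\label{limit}
\lim_{y\to0}J(y)=\bigoplus_w\vol(\bar N_w)R_w.
\end{equation}
On the other hand, if $f$ is supported over $\bar PwI$, then by \eqref{inter} the integral defining $\bar Jf(wk)$ runs over $N_w$. So the diagonal blocks of $\bar J(y)$ are
\begin{equation}\label{diag}
\bar J(y)_{ww}=\vol(N_w)\bar R_w.
\end{equation}
This holds for large $y$. The diagonal blocks are rational in $y$, so it holds wherever $\bar J(y)$ is defined.

Apply Proposition \ref{extremal} to the set of all pairs $(w^{-1}\nu,\rho)$ with $\rho$ a constituent of $E_w$. We obtain $\xi\in\Irr H$ which occurs in $X$, and we restrict all operators to the $\xi$-isotypic spaces. By the property of $\xi$ and Lemma \ref{lift}(2), the limit \eqref{limit} is then injective. It is bijective, because $J(y)$ is bijective for almost all $y$. Therefore $J(y)^{-1}$ converges to the inverse of this block diagonal limit.

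Choose $w$ and a constituent $\rho$ of $E_w$ with $\xi=i_{w^{-1}\nu}(\rho)$. Take the $(w,w)$ block of $\bar J(y)=j(y^t)J(y)^{-1}$ and compose it with $\vol(\bar N_w)R_w$. By \eqref{diag} we get
$$\vol(N_w)\vol(\bar N_w)\,\bar R_wR_w=j(y^t)\bigl(\mathrm{Id}+o(1)\bigr)\qquad(y\to0)$$
on a non-zero space. Lemma \ref{lift}(2) now gives
\begin{equation}\label{cformula}
\lim_{z\to0}j(z)=\vol(N_w)\vol(\bar N_w)\,\frac{\dim\rho}{\dim\xi}.
\end{equation}
The groups $H$ and $L_w$ are central extensions of $p$-groups, so $\dim\xi$ and $\dim\rho$ are powers of $p$. So are the two volumes.
\end{proof}

\subsection{The parameters}
We can now recover Silberger's formula for covers.

\begin{lem}\label{form}
If no twist of $\sigma$ is symmetric, then $j=c$. If $\sigma$ is symmetric, there are real numbers $a,b\ge1$ such that
$$j(z)=c\,\frac{(u-A)(u+B)}{u^2-4},\qquad u=z+z^{-1},\quad A=a+a^{-1},\quad B=b+b^{-1}.$$
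\end{lem}
\begin{proof}
In the first case $j$ is a polynomial in $z$, by (J2) and Proposition \ref{constant}. It is real on the unit circle, so it is constant. In the second case $(u^2-4)j$ is a polynomial in $u$ by (J2). By Proposition \ref{constant} it is quadratic, with leading coefficient $c>0$. By (J1) it is real and non-positive on $[-2,2]$. So it has a root $A\ge2$ and a root $-B\le-2$.
\end{proof}
This is \eqref{shape}, with $a=b=1$ in the first case. Replacing $\sigma$ by $\sigma_{-1}$ if necessary, we assume that $a\ge b$, and we put $q_1=ab$ and $q_0=a/b$. In the next two subsections $\sigma$ is symmetric.

\subsection{Formal degrees}
Let $z_0$ be a zero of $j$ with $|z_0|<1$. By (J2) and (J3), $I_P(\sigma_{z_0})$ has two constituents $\pi$ and $\pi'$, with $r_P\pi=\sigma_{z_0}$ and $r_P\pi'=\sigma_{1/z_0}$. By Casselman's criterion, $\pi$ is square integrable and $\pi'$ is not tempered. The same criterion shows that every square integrable representation in \eqref{planch} arises in this way.

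\begin{lem}\label{degrees}
We have $Dd(\pi)\in\Z[1/p]$ and $d^{-1}\in\Z[1/p]$.
\end{lem}
\begin{proof}
Frobenius reciprocity gives exact sequences
$$0\to\pi\to I_P(\sigma_{z_0})\to\pi'\to0,\qquad0\to\pi'\to I_P(\sigma_{1/z_0})\to\pi\to0,$$
and $\Ext^i_{\tG}(\pi,I_P(\sigma_z))=\Ext^i_{\tM}(\sigma_{z_0},\sigma_z)$. The block of $\sigma$ is the category of $\C[z,z^{-1}]$-modules. So the last group vanishes if $z\ne z_0$ or $i\ge2$. For $i\ge1$ we obtain
$$\Ext^i(\pi,\pi)\simeq\Ext^{i+1}(\pi,\pi')\simeq\Ext^{i+2}(\pi,\pi).$$
These groups vanish for large $i$, hence for all $i\ge1$. Thus $\tr\pi(f^\pi)=1$. Any other irreducible tempered representation has a different cuspidal support. The Bernstein center then shows that all its $\Ext$ groups with $\pi$ vanish. By the Plancherel formula, $d(\pi)=f^\pi(1)$, and Lemma \ref{ep} gives the first assertion.

The representation $\tau$ of $\tM^1$ is projective. So $f^\tau$, extended by zero to $\tM$, has trace $1$ on every $\sigma_z$ and trace $0$ on all other irreducible representations. Hence $d=f^\tau(1)$ is rational.

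Let $\ell\ne p$ be a prime, and extend the $\ell$-adic absolute value $|\cdot|_\ell$ to $\C$. A non-zero matrix coefficient $\phi$ of $\tau$ takes finitely many values. After translating and scaling it, we may assume that $|\phi|_\ell\le1$ and $\phi(1)=1$. The integral \eqref{schur} is a finite sum of values of the integrand with coefficients in $\Z[1/p]$. Thus $|d^{-1}|_\ell\le1$.
\end{proof}

\begin{prop}\label{rational}
For $i=0,1$ we have $D\,\dfrac{q_i-1}{q_i+1}\in\Z[1/p]$. In particular $q_0$ and $q_1$ are rational.
\end{prop}
\begin{proof}
Let $d_+$ and $d_-$ be the formal degrees of the square integrable representations attached to the zeros $a^{-1}$ and $-b^{-1}$ of $j$. We put $d_+=0$ if $a=1$, and $d_-=0$ if $b=1$.

Let $K$ be a small open subgroup with an Iwahori factorization with respect to $P$, such that $\sigma^{K\cap M}\neq0$. Let $\epsilon_K$ be its idempotent, and put $f_k=\epsilon_K*m_0^k*\epsilon_K$ for $k\ge1$. For an admissible representation $\Pi$, Jacquet's lemma says that $\Pi^K\to(r_P\Pi)^{K\cap M}$ is onto and that $\Pi(f_k)$ is nilpotent on the kernel. Therefore
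$$\tr\Pi(f_k)=\delta_P(m_0)^{k/2}\tr\bigl(m_0^k\mid(r_P\Pi)^{K\cap M}\bigr).$$
Also $(f_k)_\sigma(1)=(\epsilon_K)_\sigma(m_0^{-k})$, which vanishes for large $k$ because $(\epsilon_K)_\sigma$ has compact support. We substitute $f_k$ in \eqref{planch}, use \eqref{mzero} and $j(z)=j(z^{-1})$, and cancel the common factor. For large $k$ this gives
$$d\int_{|z|=1}\frac{z^{lk}}{j(z)}\,\frac{dz}{2\pi iz}+d_+a^{-lk}+d_-b^{-lk}=0.$$
By Lemma \ref{form} and the residue theorem, this reads
$$\Bigl(d_+-\frac dc\cdot\frac{a-a^{-1}}{A+B}\Bigr)a^{-lk}+\Bigl(d_--\frac dc\cdot\frac{b-b^{-1}}{A+B}\Bigr)b^{-lk}=0.$$
If $a>b$, both brackets vanish. If $a=b$, their sum vanishes and $q_0=1$. Since $A+B=(a+b)(1+a^{-1}b^{-1})$, we find that
$$\frac{q_1-1}{q_1+1}=\frac cd\,(d_++d_-),\qquad\text{and}\qquad\frac{q_0-1}{q_0+1}=\frac cd\,(d_+-d_-)\ \text{ if }a>b.$$
The assertion now follows from Proposition \ref{constant} and Lemma \ref{degrees}.
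\end{proof}

\subsection{An $\ell$-adic estimate}\label{ladicsec}
Let $\alpha$ be the simple relative root which defines $P$. There is a cocharacter $\lambda$ of the split center of $M$ with $\alpha(\lambda)=e_0$, namely $e_0$ times the sum of the fundamental coweights of the absolute simple roots above $\alpha$. The coefficient of a simple root in any root is at most $6$. So every weight of $\lambda$ on the Lie algebras of $N$ and $\bar N$ divides $e=60e_0$. Put
$$q'=\frac{q-1}{\gcd(q-1,e)}.$$
Fix a prime $\ell\neq p$, and extend $|\cdot|_\ell$ to $\C$.

\begin{prop}\label{ladic}
For $i=0,1$ we have $|q_i|_\ell=1$ and $|q_i-1|_\ell^2\le|q'|_\ell$.
\end{prop}
\begin{proof}
Let $\zeta\in F^*$ be a root of unity of order $q-1$, and let $\gamma\in\tM$ be a lift of $\lambda(\zeta)$. Rescaling by powers of $p$, which does not affect $q_0$ and $q_1$, we may assume that $N$ and $\bar N$ have $\gamma$-stable compact open subgroups of volume $1$.

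\emph{A norm on $E$.} Since $\sigma$ is cuspidal and $\sigma(m_0)=1$, each matrix coefficient of $\sigma$ takes finitely many values. Fix a non-zero smooth functional $v^*$. Then $v\mapsto\max_m|\langle\sigma(m)v,v^*\rangle|_\ell$ is an $\tM$-invariant ultrametric norm on $E$. The element $\gamma$ has finite order and is central modulo $\mu_n$. So $E$ is the direct sum of the eigenspaces of $\sigma(\gamma)$, and $\tM$ permutes them. Define $\|v\|$ as the maximum of the previous norm over the eigencomponents of $v$. This norm is still invariant. Fix an eigenvalue $\eta$ of $\sigma(\gamma)$, and let $\mathrm{pr}$ be the projection onto its eigenspace. It does not increase the norm.

\emph{A congruence for integrals.} Let $\varphi:\bar N\to E$ be locally constant, compactly supported and invariant under conjugation by $\gamma$. We claim that
\begin{equation}\label{cong}
\Bigl\|\int_{\bar N}\varphi(\bar u)\,d\bar u-\varphi(1)\Bigr\|\le|q'|_\ell\,\sup\|\varphi\|.
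\end{equation}
Take a $\gamma$-stable open subgroup $\bar U$ of the chosen subgroup of volume $1$, under which $\varphi$ is right invariant. The group $\langle\zeta\rangle$ acts on $\bar N/\bar U$. Since $\bar U$ is pro-$p$ and $q-1$ is prime to $p$, a coset fixed by some $\zeta'\in\langle\zeta\rangle$ contains a point fixed by $\zeta'$. If the coset is non-trivial, then $\lambda(\zeta')$ has a non-zero fixed vector in the Lie algebra of $\bar N$, so $\zeta'^e=1$. Thus every orbit other than $\{\bar U\}$ has cardinality divisible by $q'$. This gives \eqref{cong} with $\vol(\bar U)\varphi(1)$ in place of $\varphi(1)$. It also gives $\vol(\bar U)^{-1}\equiv1\pmod{q'}$, and the claim follows. The same holds for $N$.

\emph{The intertwining operators.} Treat $y$ as an indeterminate. Let $\mathcal I_P$ and $\mathcal I_{\bar P}$ be the representations induced from $\sigma\otimes y^{\deg}$ on $E[y,y^{-1}]$. Norm a Laurent polynomial by the maximum of the norms of its coefficients, and put $\|f\|=\sup_g\|f(g)\|$. This is finite, since $\|f(g)\|$ is a locally constant function on the flag variety.

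For $f\in\mathcal I_P$, the coefficient of a given power of $y$ in $f(\bar ug)$ has compact support in $\bar u$. Integrating coefficient by coefficient gives the Laurent expansion of $Jf(g)$ at $y=0$. Each of these integrals is a finite sum with coefficients in $\Z[1/p]$. By (J2), $\mathcal J=(1-z^2)J$ therefore maps $\mathcal I_P$ to $\mathcal I_{\bar P}$ and does not increase norms. Expanding at $y=\infty$ gives the same for $\bar{\mathcal J}=(1-z^2)\bar J$.

Suppose that $f(g\gamma)=\eta f(g)$ for all $g$. Then $f(\gamma\bar u\gamma^{-1})=\eta^{-1}\sigma(\gamma)f(\bar u)$, so $\bar u\mapsto\mathrm{pr}\,f(\bar u)$ is invariant under conjugation by $\gamma$. By \eqref{cong},
$$\bigl\|\mathrm{pr}\,\mathcal Jf(1)-(1-z^2)\,\mathrm{pr}\,f(1)\bigr\|\le|q'|_\ell\|f\|.$$
The function $\mathcal Jf$ is again an $\eta$-eigenvector of $\gamma$, so the analogous estimate for $\bar{\mathcal J}$ applies to it. Together they give
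$$\bigl\|(1-z^2)^2\bigl(j(z)-1\bigr)\,\mathrm{pr}\,f(1)\bigr\|\le|q'|_\ell\|f\|.$$
Take $f$ supported over $P\bar U$ and equal on $\bar U$ to a non-zero $\eta$-eigenvector $v\in E$, where $\bar U$ is a $\gamma$-stable compact open subgroup of $\bar N$. It satisfies $f(g\gamma)=\eta f(g)$ and $\|f\|=\|v\|$. Hence all coefficients of the polynomial $(1-z^2)^2(j(z)-1)$ have absolute value at most $|q'|_\ell$. In particular $|c-1|_\ell\le|q'|_\ell$. By Proposition \ref{constant}, $|c|_\ell=1$. So the same bound holds for the coefficients of
$$(1-z^2)^2\bigl(c^{-1}j(z)-1\bigr)=(B-A)(z+z^3)+(4-AB)z^2.$$

Put $x_i=q_i+q_i^{-1}-2$. Then $x_0+x_1=AB-4$ and $x_0x_1=(A-B)^2$. So $|x_0+x_1|_\ell\le|q'|_\ell$ and $|x_0x_1|_\ell\le|q'|_\ell^2$, which forces $|x_i|_\ell\le|q'|_\ell\le1$. It follows that $|q_i|_\ell=1$, and then $|q_i-1|^2_\ell=|x_i|_\ell\le|q'|_\ell$.
\end{proof}

\subsection{Reducibility points}\label{mainsec}
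We return to an arbitrary connected reductive group $G$. The integers $D$ and $e$ are those of the introduction.

\begin{thm}\label{mainthm}
Let $\tG$ be a finite central extension of $G$, let $P=MN$ be a maximal parabolic subgroup, and let $\sigma$ be an irreducible unitary cuspidal representation of $\tM$. After an imaginary shift of $s$, the function $j$ of $\sigma\otimes\delta_P^s$ is given by \eqref{shape}, where $z$ is a positive integral power of $q^{-s}$ and $a\ge b\ge1$. Put $q_1=ab$ and $q_0=a/b$.
\begin{enumerate}
\item The numbers $c$, $q_0$ and $q_1$ are integral powers of $p$.
\item Both $q_0+1$ and $q_1+1$ divide $2D$.
\item If $q=p$ or $q>e^4$, then $q_0$ and $q_1$ are integral powers of $q$.
\end{enumerate}
In particular, if $I_P(\sigma\otimes\delta_P^s)$ is reducible, then $\operatorname{Re}(s)$ is rational.
\end{thm}
\begin{proof}
For the assertions about $j$ we may assume that $G=G_{sc}$, by Section \ref{intersec}. The formula is Lemma \ref{form}, and the assertion on $c$ is Proposition \ref{constant}. If no twist of $\sigma$ is symmetric, then $q_0=q_1=1$. Assume that $\sigma$ is symmetric.

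By Propositions \ref{rational} and \ref{ladic}, $q_i\ge1$ is a rational number which is a unit at every prime $\ell\ne p$. This proves (1). By Proposition \ref{rational},
$$\frac{2D}{q_i+1}=D-D\,\frac{q_i-1}{q_i+1}\in\Z[1/p].$$
Either $q_i+1=2$ or $q_i+1$ is prime to $p$, so (2) follows.

For (3) we may assume that $q>e^4$. Write $q=p^f$ and $q_i=p^k$, put $Q=p^{\gcd(k,f)}$, and write $q=Q^r$. We must show that $r=1$. By Proposition \ref{ladic}, $q-1$ divides $e(q_i-1)^2$. Since $\gcd(q_i-1,q-1)=Q-1$, it divides $e(Q-1)^2$. So $\Sigma=1+Q+\dots+Q^{r-1}$ divides $e(Q-1)$. As $\gcd(\Sigma,Q-1)$ divides $r$, we get $\Sigma\mid er$. If $r\ge2$, the inequality of arithmetic and geometric means gives
$$e\ge\Sigma/r\ge Q^{(r-1)/2}\ge q^{1/4},$$
a contradiction.

Finally, (J3) holds for any reductive $G$, by the Langlands quotient theorem. So at a reducibility point $|z|$ is one of $1$, $a^{\pm1}$, $b^{\pm1}$. By (1) these are integral powers of $p^{1/2}$.
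\end{proof}

\begin{remark}
The function $j$ determines $(a,b)$, except that the pair $(a,a)$ in the variable $z$ and the pair $(a^2,1)$ in the variable $z^2$ give the same function. In both cases the only parameter different from $1$ is $a^2$. So the theorem does not depend on the choice of $z$, and for the trivial cover it applies to the parameters $q_\alpha q_{\alpha*}^{\pm1}$ of \cite{Sol}. By (1) and (2), only finitely many pairs $(q_0,q_1)$ occur for a given $G$, as the cover and $\sigma$ vary.
\end{remark}

\begin{remark}
For a given root system, (3) leaves out finitely many values of $q$, namely those $q\le e^4$ which are not prime. For these we prove only that the parameters are powers of $p$. We also do not address the second part of Lusztig's conjecture, which compares the parameters with those of unipotent representations.
\end{remark}

\section{Exponents of square integrable representations}\label{dssec}
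In this section $P=MN$ is any parabolic subgroup of $G$. Let $X^*(M)$ be the group of $F$-rational characters of $M$, and put $\mathfrak a_M=\Hom(X^*(M),\R)$. An element $\nu\in X^*(M)\otimes\R$ defines a positive unramified character $\chi_\nu$ of $M$. Every irreducible representation of $\tG$ embeds in some $I_P(\sigma\otimes\chi_\nu)$ with $\sigma$ irreducible, unitary and cuspidal. The reduction to maximal parabolic subgroups used below is well known for linear groups, see \cite{Hei}.

\begin{thm}
If $I_P(\sigma\otimes\chi_\nu)$ has an irreducible subrepresentation $\pi$ which is unitary and square integrable modulo the center, then $\nu\in X^*(M)\otimes\Q$.
\end{thm}
\begin{proof}
For a reduced root $\alpha$ of the split center of $M$, let $M_\alpha$ be the corresponding Levi subgroup in which $M$ is maximal. Let $\Psi$ be the set of $\alpha$ for which the $j$-function of $\tM_\alpha$ vanishes at $\sigma\otimes\chi_\nu$. Twisting by a character of $M_\alpha$ does not change this function. So Theorem \ref{mainthm} gives $\nu(\alpha^\vee)\in\Q$ for $\alpha\in\Psi$. Also $\nu$ vanishes on $\mathfrak a_G$. It is therefore enough to show that $\mathfrak a_G$ and the coroots of $\Psi$ span $\mathfrak a_M$.

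For $\alpha\notin\Psi$, the two representations of $\tM_\alpha$ parabolically induced from $\sigma\otimes\chi_\nu$ are isomorphic. Indeed, if $\nu(\alpha^\vee)\ne0$, the intertwining operators are regular and their product is a non-zero scalar. If $\nu(\alpha^\vee)=0$, both representations are unitary up to a twist, and they have the same constituents.

Suppose that the span is proper. Then there is a non-zero $X\in\mathfrak a_M$, orthogonal to $\mathfrak a_G$, with $\alpha(X)=0$ for all $\alpha\in\Psi$. Let $Y$ lie in the chamber of $P$. Let $P_\pm$ be the parabolic subgroup whose chamber contains $\pm X+\epsilon Y$ for small $\epsilon>0$. No root of $\Psi$ separates $P$ from $P_\pm$. Induction by stages along a minimal gallery shows that $\pi$ embeds in both $I_{P_\pm}(\sigma\otimes\chi_\nu)$. By Casselman's criterion, $\nu$ is a combination of the simple roots of $P_\pm$ with positive coefficients. Hence $\nu(X)>0$ and $\nu(-X)>0$, which is impossible.
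\end{proof}

\section{Covers of large degree}\label{largesec}
The bound in Theorem \ref{mainthm} does not depend on the cover, while the number $t$ grows with the degree. This forces the reducibility points towards the unitary axis.

Let $G$ be split, almost simple and simply connected, and suppose that $F$ contains all $n$-th roots of unity. Let $\tG$ be the $n$-fold cover of Matsumoto \cite{Mat}. For cocharacters $\lambda,\lambda'$ of the split torus, the commutator of lifts of $\lambda(u)$ and $\lambda'(v)$ is $(u,v)_n^{\langle\lambda,\lambda'\rangle}$. Here $(\cdot,\cdot)_n$ is the Hilbert symbol, and $\langle\cdot,\cdot\rangle$ is a non-zero Weyl invariant integral form which depends only on the root system. A representation is genuine if $\mu_n$ acts on it by a faithful character. Let $P=MN$ be the maximal parabolic subgroup attached to a simple root $\alpha$, and let $\omega_\alpha$ be the fundamental weight.

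\begin{cor}
There is a constant $C$, depending only on the root system of $G$, with the following property. If $\sigma$ is a genuine irreducible unitary cuspidal representation of $\tM$ and $I_P(\sigma\otimes|\omega_\alpha|^s)$ is reducible, then $|\operatorname{Re}(s)|\le C/n$.
\end{cor}
\begin{proof}
Here $\deg$ is the valuation of $\omega_\alpha$, so $z=q^{-ts}$. By (J3) and Theorem \ref{mainthm},
$$q^{t|\operatorname{Re}(s)|}\le a\le q_1\le2D.$$
The number $D$ divides the product of the orders of the reductive quotients at the vertices of an alcove, and each of these is at most $q^{\dim G}$. So $\log_q(2D)$ is bounded in terms of the root system. It remains to bound $t$ from below.

Let $\lambda$ be as in Section \ref{ladicsec}, and put $k=\langle\lambda,\alpha^\vee\rangle$. This is a non-zero integer which depends only on the root system and on $\alpha$. Choose $u\in F^*$ such that $(u,\cdot)_n$ is unramified of order $n$. The commutator with $\lambda(u)$ is a homomorphism $M\to\mu_n$. The derived group of $M$ is split and simply connected, hence perfect, and together with $\alpha^\vee(F^*)$ it generates $M$. So this homomorphism is $m\mapsto(u,\omega_\alpha(m))_n^k$. Conjugation by a lift of $\lambda(u)$ therefore shows that $\sigma$ is isomorphic to its twist by an unramified character of order $n/\gcd(n,k)$. Thus $t\ge n/|k|$.
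\end{proof}

\begin{thebibliography}{99}
\bibitem{BJ} D. Ban and C. Jantzen, The Langlands quotient theorem for finite central extensions of $p$-adic groups, \emph{Glas. Mat. Ser. III} 48 (2013).
\bibitem{BT} F. Bruhat and J. Tits, Groupes r\'eductifs sur un corps local I, \emph{Publ. Math. IH\'ES} 41 (1972).
\bibitem{CMO} T. Crisp, E. Meir and U. Onn, A variant of Harish-Chandra functors, \emph{J. Inst. Math. Jussieu} 18 (2019).
\bibitem{Dat} J.-F. Dat, Finitude pour les repr\'esentations lisses de groupes $p$-adiques, \emph{J. Inst. Math. Jussieu} 8 (2009).
\bibitem{DHKM} J.-F. Dat, D. Helm, R. Kurinczuk and G. Moss, Finiteness for Hecke algebras of $p$-adic groups, \emph{J. Amer. Math. Soc.} 37 (2024).
\bibitem{FP} D. Fratila and D. Prasad, Homological duality for covering groups of reductive $p$-adic groups, \emph{Pure Appl. Math. Q.} 18 (2022).
\bibitem{GS} D. Goldberg and D. Szpruch, Plancherel measures for coverings of $p$-adic $SL_2(F)$, \emph{Int. J. Number Theory} 12 (2016).
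\bibitem{Hei} V. Heiermann, D\'ecomposition spectrale et repr\'esentations sp\'eciales d'un groupe r\'eductif $p$-adique, \emph{J. Inst. Math. Jussieu} 3 (2004).
\bibitem{HW} V. Heiermann and C. Wu, Intertwining algebras and affine Hecke algebras for finite central extensions of classical $p$-adic groups with application to metaplectic groups, arXiv:2508.04303.
\bibitem{KP} T. Kaletha and G. Prasad, \emph{Bruhat--Tits theory: a new approach}, Cambridge University Press, 2023.
\bibitem{Li} W.-W. Li, La formule des traces pour les rev\^etements de groupes r\'eductifs connexes. II. Analyse harmonique locale, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 45 (2012).
\bibitem{Lus} G. Lusztig, Open problems on Iwahori--Hecke algebras, preprint, 2020.
\bibitem{Mat} H. Matsumoto, Sur les sous-groupes arithm\'etiques des groupes semi-simples d\'eploy\'es, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 2 (1969).
\bibitem{MS} R. Meyer and M. Solleveld, Resolutions for representations of reductive $p$-adic groups via their buildings, \emph{J. Reine Angew. Math.} 647 (2010).
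\bibitem{MP} A. Moy and G. Prasad, Jacquet functors and unrefined minimal $K$-types, \emph{Comment. Math. Helv.} 71 (1996).
\bibitem{Oh} K. Ohara, On parameters of Hecke algebras for $p$-adic groups, preprint, 2025.
\bibitem{SS} P. Schneider and U. Stuhler, Representation theory and sheaves on the Bruhat--Tits building, \emph{Publ. Math. IH\'ES} 85 (1997).
\bibitem{Sh} F. Shahidi, A proof of Langlands' conjecture on Plancherel measures; complementary series for $p$-adic groups, \emph{Ann. of Math.} 132 (1990).
\bibitem{Sil} A. Silberger, Special representations of reductive $p$-adic groups are not integrable, \emph{Ann. of Math.} 111 (1980).
\bibitem{Sol} M. Solleveld, Parameters of Hecke algebras for Bernstein components of $p$-adic groups, arXiv:2103.13113.
\bibitem{Sz} D. Szpruch, On Shahidi local coefficients matrix, \emph{Manuscripta Math.} 159 (2019).
\bibitem{TV} D. Treumann and A. Venkatesh, Functoriality, Smith theory, and the Brauer homomorphism, \emph{Ann. of Math.} 183 (2016).
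\bibitem{Wal} J.-L. Waldspurger, La formule de Plancherel pour les groupes $p$-adiques (d'apr\`es Harish-Chandra), \emph{J. Inst. Math. Jussieu} 2 (2003).
\bibitem{Zou} J. Zou, Simple type theory for metaplectic covers of $\mathrm{GL}(r)$ over a non-archimedean local field, arXiv:2308.16143.
\bibitem{Ty} Types for reductive $p$-adic groups, preprint, arXiv:2612.43284.
\bibitem{HT} Hecke algebras of types, preprint, arXiv:2612.44420.
\end{thebibliography}
\end{document}
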